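# The Gaussian free field limit of disordered integer-valued height functions at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dario, van Engelenburg and Garban proved that planar integer-valued height functions with percolation disorder have logarithmic variance at high temperature. We identify their quenched scaling limit at every temperature. For the discrete Gaussian, XY and solid-on-solid height functions in an i.i.d. environment, the limit is σ times the Gaussian free field, with σ deterministic. We also prove the Nelson–Kosterlitz inequality in the presence of disorder: either σ = 0 or σ² ≥ 2/π. With free boundary conditions, both conclusions extend to all homogeneous annealed Gaussian potentials, convex or not. The proofs use neither reflection positivity nor a small parameter.

## 1. Introduction

### The model

Each edge $e$ of $\mathbb Z^2$ carries a probability mass function $w_e$ on $\mathbb Z$. The $w_e$ are i.i.d., possibly deterministic, and $\mathbb E$ denotes the average over them. We assume that almost surely:

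- **(W1)** $w_e(k)=\int e^{-ak^2}\mu_e(da)$ for a finite measure $\mu_e$ on $(0,\infty]$.
- **(W2)** For each integer $j\ge0$, $w_e(j+|k|)=w_e(k)\,v_{e,j}(k)$, where $v_{e,j}\ge0$ is positive definite on $\mathbb Z$.
- **(W3)** $\sum_k w_e(k)e^{t_0k}\le C_0$ for fixed constants $t_0,C_0>0$.

The main examples, verified in Section 7, are
$$w_\beta(k)\propto e^{-|k|^\alpha/2\beta}\quad(1\le\alpha\le2),\qquad w_\beta(k)\propto I_k(\beta).\tag{1}$$
They include the discrete Gaussian model ($\alpha=2$), the solid-on-solid (SOS) model ($\alpha=1$) and the XY height function (Bessel weights). The parameter $\beta$ may be a bounded random variable. The weight $\delta_0$, which freezes an edge, is also allowed. Taking $w_e=w_\beta$ with probability $p$, and $w_e=\delta_0$ otherwise, gives the *diluted* models of [DvEG].

Orient the edges in the positive coordinate directions and write $\eta_e=\varphi_{x+e_i}-\varphi_x$ for $e=(x,x+e_i)$. A function $\varphi:\mathbb Z^2\to\mathbb Z$ has weight $\prod_e w_e(\eta_e)$. At scale $L$, we identify $D\subset\mathbb R^2$ with $\mathbb Z^2\cap LD$. Let $P^0_D$ be the measure with $\varphi=0$ outside $D$. For a rectangle $R$, let $P_R$ be the free measure, which uses only edges inside $R$ and is defined modulo constants.

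All test functions $f$ and vector fields $F$ are bounded and Riemann integrable. Set
$$\varphi(f)=L^{-2}\sum_x f(x/L)\varphi_x,\qquad \eta(F)=L^{-1}\sum_{e=(x,x+e_i)}F_i(x/L)\,\eta_e .$$
Let $\bar\varphi_R$ be the average of $\varphi$ on $R$, and let $\varphi^\circ=\varphi-\bar\varphi_R$. The Dirichlet and Neumann Gaussian free fields (GFFs) have variances
$$G_D(f)=\sup_{g\in H^1_0(D)}\int(2fg-|\nabla g|^2),\qquad N_R(f)=\sup_{g\in H^1(R)}\int_R(2fg-|\nabla g|^2),$$
where $\int_Rf=0$ in the second formula.

### Previous results

**Without disorder.** Fröhlich and Spencer [FS] proved logarithmic delocalisation at high temperature. Lammers [L] proved, for the weights (1), that the variance in a box of size $L$ is either bounded or at least $c\log L$, with a universal but unidentified $c$. He conjectured a GFF limit throughout the delocalised phase. Bauerschmidt, Park and Rodriguez [BPR] proved this limit for the discrete Gaussian model at high temperature.

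A 2026 OpenAI preprint [O] treats the homogeneous discrete Gaussian model throughout its rough phase, including the universal critical coefficient, and companion preprints treat the critical XY model. We did not have these texts at hand and describe them from memory; the spin results of [O] are discussed in [PW]. We use none of their results, and we claim no novelty for the homogeneous discrete Gaussian and XY models. GFF limits are also known for six-vertex heights [DKLM] and for the tilted SOS model at low temperature [LL].

**With disorder.** The best result is [DvEG, Theorem 1.6]: for $p>1/2$ and large $\beta$, the averaged variance of the diluted discrete Gaussian and XY heights is at least $c\log L$. Pei [P] has since proved continuity of the critical curve of the diluted XY spin model. To our knowledge, no scaling limit was known for these disordered height functions at any temperature, nor for the SOS model at zero slope.

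### New results

**Theorem 1.** Under (W1)–(W3) there is a deterministic $\sigma\ge0$ such that, for every bounded Lipschitz domain $D$ and every $f$,
$$\log E^0_D\,e^{\varphi(f)}\longrightarrow\tfrac12\sigma^2G_D(f)\qquad(L\to\infty),$$
in probability with respect to the environment.

The gradients under $P^0_D$ also have an infinite-volume limit. Under that measure, $\log E e^{\eta(F)}\to\frac12\sigma^2\|\mathcal PF\|_2^2$ in probability for every $F\in C_c^\infty$, where $\mathcal P$ is the orthogonal projection onto gradient fields.

Thus the quenched field converges to $\sigma$ times the GFF, in finite-dimensional distributions and with all moments.

**Theorem 2.** Let $V(L)$ be the $\mathbb E$-average of the variance of $\varphi_0$ with zero boundary values outside $\{-L,\dots,L\}^2$. Then
$$V(L)=\Big(\frac{\sigma^2}{2\pi}+o(1)\Big)\log L,\qquad\text{and}\qquad \sigma^2\in\{0\}\cup[2/\pi,\infty).$$

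The constant $\sigma^2$ is the stiffness of the dual spin model (Section 3), and $2/\pi$ is the universal jump predicted by Nelson and Kosterlitz [NK].

**Corollary 3.** For each family in (1) and each $p\in(1/2,1]$, there is $\beta_c(p)\in(0,\infty)$ such that the diluted model has $\sigma=0$ for $\beta<\beta_c(p)$ and $\sigma^2\ge2/\pi$ for $\beta\ge\beta_c(p)$. In particular, the limit at the critical point is a non-degenerate GFF. For $p=1$, $\beta_c$ is the roughening point, so the convergence statement in Lammers' conjecture holds for all the weights (1).

**Theorem 4 (non-convex potentials).** Let $w_e=w$ be deterministic, satisfy (W1) and have finite variance. There is $\sigma^2\in\{0\}\cup[2/\pi,\infty)$ such that, under the free measure on a square $R$, $\varphi^\circ(f)$ converges in law to $\mathcal N(0,\sigma^2N_R(f))$ for every mean-zero $f$. Moreover, $\sigma>0$ whenever $V(L)\ge c\log L$.

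By [DvEG, Theorem 1.9], this last condition holds for every annealed Gaussian potential at high temperature, including $|\nabla\varphi|^\alpha$ with $0<\alpha<1$.

We do not prove that $\sigma^2=2/\pi$ at $\beta_c(p)$. Nor do we prove that $\sigma=0$ implies bounded variance in the presence of disorder.

### Method

Subadditivity defines $\sigma$ and gives a Gaussian upper bound, which is sharp for the average slope. This is in the spirit of subadditive homogenisation. As we recall it, it is also the starting point of [O], which then uses reflection positivity. Quenched disorder destroys reflection positivity, so a different mechanism is needed.

We add a weak mass. Sign clusters show that the massive covariance is asymptotically nonnegative, so it defines a Dirichlet form. Integration by parts bounds this form on linear functions. Dirichlet forms decrease under the contraction $t\mapsto e^{it}$, so the same bound holds on plane waves. This forces equality in the Gaussian upper bound. A second cluster argument passes from free to zero boundary conditions.

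## 2. Correlation inequalities and flows

Call a probability measure on a lattice $\Lambda$ *admissible* if it has finite second moments and its weight is a finite product of factors $w(Y)$ and $e^{\cos Y}$. Here the $Y$ are real linear forms and the $w$ are as in (W1). For a linear form $X$, write
$$\Psi(X)=\log Ee^X,\qquad\chi(X)=E\cos X.$$

The following lemma is a version of the inequalities of Regev and Stephens-Davidowitz [RS], proved by Ginibre's duplication method [G]. See also [AHPS, vEL].

**Lemma 5.** Let $P$ be admissible.

(a) Reweighting $P$ by a nonzero, nonnegative, positive definite function decreases $\Psi(X)$ and $\operatorname{Var}X$, and increases $\chi(X)$.

(b) We have $\Psi(X+Y)+\Psi(X-Y)\ge2\Psi(X)+2\Psi(Y)$, and
$$\Psi(X)\ge\tfrac12\operatorname{Var}X,\qquad \chi(X)\ge e^{-\frac12\operatorname{Var}X}.$$

*Proof.* Let $\eta,\eta'$ be independent samples, and put $u=\eta+\eta'$ and $v=\eta-\eta'$. We claim that $\langle A,B\rangle=E[A(u)B(v)]$ is positive semidefinite. Its kernel is a product of $\mathbf 1\{u-v\in2\Lambda\}$ and factors of the following two kinds, with $s=Y(u)$ and $t=Y(v)$:
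$$w\big(\tfrac{s+t}2\big)w\big(\tfrac{s-t}2\big)=\iint e^{-(a+b)(s^2+t^2)/4}\cosh\tfrac{(a-b)st}{2}\,\mu(da)\mu(db),\qquad e^{2\cos(s/2)\cos(t/2)}.$$
The indicator is that of an equivalence relation. The other factors are positive semidefinite by power series expansion, with an atom at $\infty$ treated as a limit. The Schur product theorem proves the claim.

The difference formulas for $\cos$ and $\cosh$ give
$$\operatorname{Cov}(\cos X,\cos Y)=2\langle A,A\rangle,\qquad \operatorname{Cov}(\cosh X,\cos Y)=-2\langle B,B\rangle,$$
where $A=\sin\frac X2\sin\frac Y2$ and $B=\sinh\frac X2\sin\frac Y2$. Likewise $\operatorname{Cov}(X^2,\cos Y)\le0$. A real positive definite function is a positive mixture of cosines, so (a) follows.

Next, $\langle\cosh X,\cosh Y\rangle=e^{\Psi(X+Y)+\Psi(X-Y)}$. Cauchy–Schwarz for the functions $\cosh\frac{X\pm Y}2$ gives the first inequality in (b), and hence $\Psi(2X)\ge4\Psi(X)$. The same argument with cosines gives $\chi(2X)\ge\chi(X)^4$. Iterate these inequalities starting from $2^{-j}X$, and let $j\to\infty$. ∎

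Our measures are laws of independent variables $\eta_e$ conditioned to lie in a subgroup. Indicators of subgroups are positive definite. Therefore removing constraints increases $\Psi$ and variances, and decreases $\chi$. We call this *cutting*. For example, we may enlarge the domain of $P_D^0$, or replace a measure by independent free measures on disjoint rectangles with all remaining edges independent.

Removing all constraints gives
$$\Psi\Big(\sum_eF_e\eta_e\Big)\le C\sum_eF_e^2\qquad\text{if }\max_e|F_e|\le t_0/2.\tag{2}$$
A *flow* for a linear form is a representation of it as $\sum_eF_e\eta_e$.

**Lemma 6.** Let $Q'\subset Q$ be lattice rectangles with sides comparable to $\ell'$ and $\ell$, respectively. The following forms have flows supported in $Q$.

(a) $\sum_Qa_x\varphi_x$, where $\sum a_x=0$, with $\|F\|_r\le C\ell\|a\|_r$ for both $r=2$ and $r=\infty$.

(b) $\bar\varphi_{Q'}-\bar\varphi_Q$, with $\|F\|_2\le C\log(2+\ell/\ell')$ and $\|F\|_\infty\le C/\ell'$.

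(c) $\bar\varphi_{Q'}$, with $\|F\|_\infty\le C/\ell$, provided that $\ell'\asymp\ell$ and $\varphi$ is constrained to vanish on a path in $Q$ of diameter at least $c\ell$.

*Proof.* For (a), equalise the mass along each row and then along each column. For (b), apply (a) along a chain of rectangles of geometrically increasing size. In (c), the path meets at least $c'\ell$ rows or at least $c'\ell$ columns. Use (a) to spread the unit mass uniformly over those lines, and send it along each line to a zero of $\varphi$. ∎

Call a sequence of forms *negligible* if it has flows with $\|F\|_2\to0$ and $\|F\|_\infty=O(1/L)$. By (2) and the convexity bound
$$\Psi(X+Y)\le(1-\delta)\Psi\big(X/(1-\delta)\big)+\delta\,\Psi(Y/\delta),$$
negligible forms do not affect the limits below. For the same reason, test functions and vector fields may be approximated in $L^2$.

For a mean-zero step function $f$ on $R$, the construction in (a) gives, up to a negligible form,
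$$\varphi^\circ(f)=\eta(F_f),\qquad\text{where }F_f\text{ is piecewise affine and }\int_R F_f=\int_R xf(x)\,dx.\tag{3}$$

## 3. The constant σ and the affine modes

In a free square of side $\ell$, let $S_\ell$ be the sum of the horizontal gradients, and put $s(\ell)=\ell^{-2}\,\mathbb E\operatorname{Var}S_\ell$. Cutting gives $s(L)\le s(\ell)+C/\ell+C\ell/L$. Hence we may define
$$\sigma^2=\lim_{\ell\to\infty}s(\ell)=\inf_\ell\big(s(\ell)+C/\ell\big).\tag{4}$$
By Fourier duality, $-\log\chi(tS_\ell)$ is the free energy cost of a boundary twist of slope $t$ in the dual spin model. So $\sigma^2$ is the stiffness of that model.

**Lemma 7.** The following hold in probability for the free measures on any lattice rectangles whose rescalings converge to $R$.

- **(A)** For every $F$, $\ \Psi(\eta(F))\le\frac12\sigma^2\int_R|F|^2+o(1)$.
- **(B)** For every constant vector $\kappa$, $\ \operatorname{Var}\eta(\kappa)\to\sigma^2|\kappa|^2|R|$.

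*Proof.* For (A), it suffices to treat step functions $F$. Cut $R$ into squares of fixed side $\ell$. A square on which $F=\kappa$ contributes $\kappa\cdot K\kappa/(2L^2)+O_\ell(L^{-3})$, where $K$ is the covariance matrix of its summed gradient. These matrices are bounded and i.i.d., and $\mathbb EK=\ell^2s(\ell)\,\mathrm{Id}$ by lattice symmetry. The remaining edges contribute $O(1/\ell)+o(1)$, by (2). Apply the law of large numbers, and then let $\ell\to\infty$.

For (B), tile a much larger square by translates of the given lattice rectangle and cut. This gives $\mathbb E\operatorname{Var}\eta(\kappa)\ge\sigma^2|\kappa|^2|R|-o(1)$. The variance is bounded, and (A) with Lemma 5(b) gives the matching upper bound in probability. This proves (B). ∎

Statement (A) implies
$$\Psi_R(\varphi^\circ(f))\le\tfrac12\sigma^2N_R(f)+o(1),\qquad \Psi^0_D(\varphi(f))\le\tfrac12\sigma^2G_D(f)+o(1).\tag{5}$$
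To see this, let $g$ be the maximiser in the definition of $N_R(f)$ or $G_D(f)$. By the standard density theorems for $H(\mathrm{div})$, there are smooth $F$ for which $F-\nabla g$ and $f+\operatorname{div}F$ are arbitrarily small in $L^2$ of the domain. In the Neumann case, $F$ can be taken compactly supported. Sum by parts, apply (A) to $F$ restricted to the domain, and bound the remainder by (2) and Lemma 6(a).

By (5) and Lemma 5(b), **it remains only to prove the matching lower bounds on variances.**

**Subsequences.** To prove convergence in probability, we start from an arbitrary sequence of scales. We extract a subsequence along which countably many statements such as (A) and (B) hold almost surely, and then fix the environment. A further diagonal extraction makes the joint laws of the $\eta(F)$ converge, together with their Laplace transforms. Countably many $F$ suffice, by (2). We keep the notation $\eta(F)$ for the limits.

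**Lemma 8.** In any such limit, $X=(\eta(e_1),\eta(e_2))$ has law $\mathcal N(0,\sigma^2|R|\,\mathrm{Id})$ and is independent of $\{\eta(F):\int_RF=0\}$.

*Proof.* Let $\int_R F=0$, and set
$$q(t)=\Psi\big(\eta(F+t\kappa)\big)-\tfrac12\sigma^2|R||\kappa|^2t^2.$$
By (A), $q$ is bounded above on $\mathbb R$. By Lemma 5(b) and (B), $q(t+s)+q(t-s)\ge2q(t)$, so the continuous function $q$ is convex. It is therefore constant. This is the required factorisation of the joint Laplace transform. ∎

The next lemma says that the average height does not feel the integer constraint. Note that $\cos(2\pi k\bar\varphi_R+\eta(F))$ depends only on the gradients when $k$ is an integer.

**Lemma 9.** Suppose that $\sigma>0$ and $R$ is a square. Then, in probability:

- **(C)** For every $F$ and every integer $k\ne0$, $\ \chi_R\big(2\pi k\bar\varphi_R+\eta(F)\big)\to0$.

*Proof.* By scaling, take $R$ to be a unit square. Let $T$ be a horizontal row of $N$ translates of $R$. Let $Z_1,Z_N$ be the translates of the given form to the two end squares. Let $\chi_1,\chi_N$ be the corresponding cosine expectations under the free measures on those squares. They are nonnegative and i.i.d.

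Modulo $2\pi$, each $Z_j$ is a linear form in the gradients of its own square. Cutting therefore gives $\chi_1\chi_N\le\chi_T(Z_N-Z_1)$.

By (3), up to a negligible form, $Z_N-Z_1=\eta(F')$ with $\int_TF'=2\pi k(N-1)e_1$. By Lemma 8, every limit of this variable has an independent Gaussian component of variance $4\pi^2k^2\sigma^2(N-1)^2/N$. Hence
$$\limsup_L\,(\mathbb E\chi_1)^2\le e^{-2\pi^2\sigma^2(N-1)^2/N}.$$
Let $N\to\infty$. ∎

## 4. Sign clusters in the presence of a weak mass

This section is deterministic. Write $Q_r=[-r,r)^2$. We use two geometries:
$$U=A=Q_{1/2},\qquad\text{or}\qquad U=Q_5,\quad A=Q_3\setminus Q_2.$$
Partition $U$ into cells $c$ of side $1/n$, with $n$ even. Let $\Pi$ replace a function by its average on each cell. For $m\ge1$, define a probability measure on all functions $\varphi:U\to\mathbb Z$ by
$$P(\varphi)\propto e^{-H(\varphi)}\prod_{e\subset U}w_e(\eta_e),\qquad H(\varphi)=\frac m2\|\mathbf 1_A\Pi\varphi\|^2.$$
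Here $\|\cdot\|$ denotes the $L^2$ norm or its Riemann sum. We always let $L\to\infty$ first, then $n\to\infty$, and then $m\to\infty$. In this section, $\Psi(f)$ abbreviates $\Psi(\varphi(f))$.

The measure $P$ is admissible. Regard the sums of $\varphi$ over the cells of $A$ as additional integer coordinates with Gaussian weights, and cut them from the gradients. By Poisson summation, the weight $e^{-k^2/2J}$ on $\mathbb Z$ has log-Laplace transform at most $Jt^2/2$. Thus
$$\Psi_P(f)\le\Psi_{P_U}(f-\rho)+\frac{\|\rho\|^2}{2m}\tag{6}$$
whenever $\rho$ is constant on cells, is supported in $A$, and has the same lattice sum as $f$.

Take $\rho$ constant on $A$, and use (2) and Lemma 6. For a fixed step function $f$ and large $L$, we obtain
$$\Psi_P(tf)\le\gamma(f)t^2\quad(|t|\le L^{2/3}),\qquad\gamma(f)=C\|f\|^2.\tag{7}$$
For a cell, Lemma 6(b) allows the better value $\gamma(\mathbf 1_c)=Cn^{-4}\log^2n$.

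Lemma 6(b) also gives $P(|\varphi_x|>t)\le e^{C\log^2L-ct}$. We may therefore discard terms involving a height larger than $\sqrt L$ in absolute value, at a cost $o(1)$ in every estimate below.

**Clusters.** We use the standard percolation representation of the signs (see [S, LO]). Given $\varphi$, independently open each edge $e=xy$ having $\varphi_x\varphi_y>0$ with probability
$$1-w_e(|\varphi_x|+|\varphi_y|)/w_e(\varphi_x-\varphi_y).$$
All other edges are closed. The sign of $\varphi$ is constant on each cluster, and a closed edge always has joint weight $w_e(|\varphi_x|+|\varphi_y|)$. In the second geometry, we also *mark* each $x\in Q_1$ independently with probability $1-e^{-|\varphi_x|/L^2}$.

Let $\mathcal S$ be one of the following random families of sets. The last two are used only in the second geometry.

- **(I)** All clusters, including singletons.
- **(II)** One set: the union of the clusters containing a mark.
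- **(III)** One set: the union of the clusters meeting $U\setminus Q_4$.

Write $\varphi_S=\varphi\mathbf 1_S$ and $\psi=\varphi-\varphi_S$. Condition on $S\in\mathcal S$ and on $\varphi_S$. The edges leaving $S$ are closed, and in case (II) there is no mark outside $S$. There is no other restriction outside $S$. Expanding $H(\varphi_S+\psi)$ shows that the conditional law of $\psi$ is proportional to
$$e^{-\psi(\rho_S)}P_S(d\psi),\qquad\rho_S=m\mathbf 1_A\Pi\varphi_S,$$
where $P_S$ is $P$ reweighted by
$$\mathbf 1\{\psi=0\text{ on }S\}\prod_{e=xy:\ x\in S,\ y\notin S}v_{e,|\varphi_x|}(\psi_y),$$
and also by $\prod_{y\in Q_1}e^{-|\psi_y|/L^2}$ in case (II). All these factors are positive definite, by (W2). So Lemma 5(a) compares $P_S$ with both $P$ and $P(\,\cdot\mid\varphi=0\text{ on }S)$.

We now show that the tilt by $\rho_S$ can be ignored.

**Lemma 10.** Fix $m$.

(a) There are $\varepsilon_n\to0$ such that, for all step functions $f,f'$,
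$$\limsup_L\Big|E[\varphi(f)\varphi(f')]-E\sum_{\text{clusters }S}\varphi_S(f)\varphi_S(f')\Big|\le\varepsilon_n\|f\|\|f'\|.$$

(b) In cases (II) and (III), the expected total variation distance between $P_S$ and the conditional law of $\psi$ tends to zero as $L\to\infty$ and then $n\to\infty$.

*Proof.* Let $\Psi_S$ be the log-Laplace transform under $P_S$. We first claim that, when $\max|\varphi_S|\le\sqrt L$,
$$\Psi_S(2\rho_S)\le b_S:=Cm^2\log^2n\sum_c\varphi_S(\mathbf 1_c)^2.\tag{8}$$
Indeed, $\psi(\rho_S)=m\sum_{c\subset A}\varphi_S(\mathbf 1_c)\bar\psi_c$. Let $c^+$ be the block of at most nine cells equal or adjacent to $c$. If $S$ lies in a single such block, the sum has at most nine terms, and (8) follows from (7) and convexity.

Otherwise, for every cell $c\subset A$ meeting $S$, the set $S$ contains a path from $c$ that leaves $c^+$. In case (I), this is because $S$ is connected. In cases (II) and (III), every cluster in $S$ meets a set at distance at least 1 from $A$. Lemma 6(c) then gives a flow for $\bar\psi_c$, supported in $c^+$ and bounded by $Cn/L$. These supports have bounded overlap, so (2) gives (8).

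By convexity, $\Psi_S\ge0$, (7) and (8), for $0<t\le L^{2/3}/2$ we have
$$\big|E[\psi(f')\mid S,\varphi_S]\big|\le\max_\pm\frac{\Psi_S(\pm tf'-\rho_S)-\Psi_S(-\rho_S)}t\le\frac{b_S+4\gamma(f')t^2}{2t}.$$
The optimal $t$ is $O(\sqrt L)$, and it gives the bound $2\sqrt{b_S\gamma(f')}$. Put
$$d(f)=E\sum_{S\in\mathcal S}\varphi_S(f)^2,\qquad b=E\sum_{S\in\mathcal S}b_S=Cm^2\log^2n\sum_cd(\mathbf 1_c).$$
Both are finite for each $L$. By Cauchy–Schwarz,
$$\Big|E\sum_{S\in\mathcal S}\varphi_S(f)\,(\varphi-\varphi_S)(f')\Big|\le2\sqrt{d(f)\,b\,\gamma(f')}+o(1).\tag{9}$$

The quantity $E\sum_S\varphi_S(f)\varphi(f)$ equals $\operatorname{Var}\varphi(f)\le2\gamma(f)$ in case (I). In the other cases it is at most $\sqrt{2\gamma(f)d(f)}$. So (9) with $f'=f$ gives
$$d(f)\le C\gamma(f)(1+b)+o(1).\tag{10}$$
Apply this to each $\mathbf 1_c$ and sum over the $O(n^2)$ cells:
$$b\le Cm^2n^{-2}\log^4n\,(1+b)+o(1).$$
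For large $n$ we can absorb $b$ into the left side, obtaining $\limsup_Lb\le Cm^2n^{-2}\log^4n$.

Now (a) follows from (9) and (10). For (b), the density of the conditional law with respect to $P_S$ has second moment at most $e^{b_S}$, and $b_S\to0$ in probability. ∎

## 5. Free boundary conditions

**Proposition 11.** For a square $U$ and a mean-zero $f$, we have $\Psi_U(\varphi^\circ(f))\to\frac12\sigma^2N_U(f)$ in probability.

*Proof.* By (5), we may assume that $\sigma>0$. By scaling and stationarity, take $U=Q_{1/2}$. Fix an environment and a subsequence along which (A), (B) and (C) hold and the joint laws converge. Let $h^\circ$ be the limit of $\varphi^\circ$, and set $G(f)=\operatorname{Var}h^\circ(f)$. We know that $G\le\sigma^2N_U$, and we must prove equality.

**Step 1: the massive limit.** By (3) and Lemma 8,
$$h^\circ(x)=X\cdot x+h'(x),$$
where $X\sim\mathcal N(0,\sigma^2\mathrm{Id})$ is independent of $h'$. By (C), $\bar\varphi_U$ modulo 1 is asymptotically uniform and independent of $(X,h')$.

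Take $P$ as in Section 4, with $A=U$. Expectations under $P$ are ratios of free expectations of sums $\sum_{j\in\mathbb Z}(\Theta e^{-H})(\varphi+j)$. Suppose that $\Theta$ is a continuous, polynomially bounded function of finitely many variables $\varphi(f)$ and $\eta(F)$. Then this sum is a continuous, polynomially bounded function of $\bar\varphi_U$ modulo 1 and finitely many gradient observables.

Consequently, the field under $P$ converges, with all moments, to
$$h=t+X\cdot x+h',\qquad\text{with law proportional to }\ e^{-H(h)}e^{-|X|^2/2\sigma^2}\,dt\,dX\,\mathrm{Law}(dh'),\tag{11}$$
where $t$ ranges over $\mathbb R$. Let $\Gamma$ be the covariance of $h$. For functions constant on cells, define
$$\mathcal E(g)=m\|g\|^2-m^2\Gamma(g,g).$$

**Step 2: integration by parts.** Integration by parts in $t$ gives $m\Gamma(g,1)=\int g$. Therefore
$$\mathcal E(g)=\frac{m^2}2\sum_{c,c'}\Gamma(\mathbf 1_c,\mathbf 1_{c'})\,(g_c-g_{c'})^2.\tag{12}$$
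Fix $\kappa\in\mathbb R^2$, and set $\xi=\Pi(\kappa\cdot x)$ and $Y=\kappa\cdot X$. Integration by parts in $X$ in the direction $\kappa$, applied to the observables $h(\xi)$ and $Y$, gives
$$\|\xi\|^2=\sigma^{-2}E[h(\xi)Y]+m\Gamma(\xi,\xi),\qquad|\kappa|^2=\sigma^{-2}E[Y^2]+mE[h(\xi)Y].$$
Hence
$$\mathcal E(\xi)=m\sigma^{-2}E[h(\xi)Y]\le|\kappa|^2/\sigma^2.\tag{13}$$

**Step 3: contraction.** The kernel
$$\Phi(c,c')=(\xi_c-\xi_{c'})^2-|e^{i\xi_c}-e^{i\xi_{c'}}|^2$$
is nonnegative. It is a sum of six products $f(c)f'(c')$, with factors bounded uniformly in $n$. Also, $\varphi_S(\mathbf 1_c)\varphi_S(\mathbf 1_{c'})\ge0$ for every cluster $S$. Lemma 10(a), applied to the six products, therefore gives
$$\sum_{c,c'}\Gamma(\mathbf 1_c,\mathbf 1_{c'})\Phi(c,c')\ge-C_\kappa\varepsilon_n.$$
Together with (12) and (13), this yields
$$\mathcal E(\cos\xi)+\mathcal E(\sin\xi)\le|\kappa|^2/\sigma^2+C_\kappa m^2\varepsilon_n.\tag{14}$$

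**Step 4: removing the mass.** Let $g,u$ be constant on cells, with $\int u=0$. The second-order part of (6), with $f=mg$ and $\rho=mg-u$, gives in the limit
$$m^2\Gamma(g,g)\le G(u)+\|mg-u\|^2/m.$$
Equivalently,
$$2\int gu\le\mathcal E(g)+G(u)+\|u\|^2/m.$$
Fix mean-zero dyadic step functions $u_1,u_2$, and apply this inequality to the pairs $(\cos\xi,u_1)$ and $(\sin\xi,u_2)$. Use (14), let $n\to\infty$ along powers of 2, and then let $m\to\infty$. With $g_1=\cos(\kappa\cdot x)$ and $g_2=\sin(\kappa\cdot x)$, we obtain
$$2\int(g_1u_1+g_2u_2)\le|\kappa|^2/\sigma^2+G(u_1)+G(u_2).\tag{15}$$

Since $0\le G\le\sigma^2N_U$, both $G$ and (15) extend by continuity to the dual of $H^1(U)/\mathbb R$. Let $g^*$ denote the functional $\int\nabla g\cdot\nabla(\cdot)$, and take $u_j=g_j^*/\sigma^2$. Since $\int(|\nabla g_1|^2+|\nabla g_2|^2)=|\kappa|^2$, inequality (15) becomes
$$G(g_1^*)+G(g_2^*)\ge\sigma^2|\kappa|^2=\sigma^2\big(N_U(g_1^*)+N_U(g_2^*)\big).$$
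So the positive semidefinite form $\sigma^2N_U-G$ vanishes on $g_1^*$ and $g_2^*$, for every $\kappa$. Its null set is a closed subspace, and plane waves span a dense subspace of $H^1(U)$. Thus $G=\sigma^2N_U$. ∎

## 6. Zero boundary conditions

**Proposition 12.** For $g$ smooth and compactly supported in the interior of $Q_1$, we have, in probability,
$$\operatorname{Var}^0_{Q_4}\varphi(\Delta g)\ge\sigma^2\int|\nabla g|^2-o(1).$$

*Proof.* Assume that $\sigma>0$, and use the second geometry of Section 4. Fix an environment and a subsequence along which (C) and Proposition 11 hold on $U$. As in (11), the field under $P$ converges to a centred Gaussian field with
$$\Gamma(f,f)=\sup_{u\in H^1(U)}\Big\{2\int fu-\sigma^{-2}\int|\nabla u|^2-m\int_A(\Pi u)^2\Big\}.$$
Cover a neighbourhood of $\partial Q_4$ by finitely many squares $B$ of small side $\varepsilon$, each meeting $\partial Q_4$. Put $f_B=\mathbf 1_B/|B|$. The variational formula gives three facts.

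1. $\Gamma(\Delta g,\Delta g)=\sigma^2\int|\nabla g|^2$, because the maximiser is $-\sigma^2g$.
2. $\Gamma(f_B,f_B)\to\infty$ as $\varepsilon\to0$, uniformly in $m$ and $n$. To see this, restrict $u$ to functions supported in a ball of radius $1/2$ around $B$.
3. $\Gamma(\mathbf 1_{Q_1},f_B)\to0$ as $n\to\infty$ and then $m\to\infty$. Indeed, the limiting variational problem requires $u=0$ on $A$, and $A$ separates $Q_1$ from $B$.

**Marked clusters do not reach $\partial Q_4$.** Let $S$ be as in (II). If $S$ meets $B$, then it contains a path from $B$ to $Q_1$. Lemma 6(c) then bounds $\operatorname{Var}_{P_S}\psi(f_B)$ by a constant. Hence, on this event,
$$E_{P_S}e^{-|\psi(f_B)|}\ge c_0,$$
where $c_0>0$ does not depend on $\varepsilon$, $m$ or $n$.

By fact 2, we can fix $\varepsilon$ so that $a_B:=E_Pe^{-|\varphi(f_B)|}\le c_0/2$ for large $L$. The function $e^{-|y|}$ is positive definite, so Lemma 5(a) gives $E_{P_S}e^{-|\psi(f_B)|}\ge a_B$ for every $S$. The same function is 1-Lipschitz, so Lemma 10(b) gives
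$$a_B\ge a_B+\frac{c_0}2\,P(S\cap B\ne\emptyset)-E|\varphi_S(f_B)|-o(1).$$

Given the field and the open edges, a cluster $K$ is marked with probability at most $|\varphi_K(\mathbf 1_{Q_1})|$. Since the sign is constant on $K$, Lemma 10(a) gives
$$E|\varphi_S(f_B)|\le E\sum_K\varphi_K(\mathbf 1_{Q_1})\varphi_K(f_B)=\Gamma(\mathbf 1_{Q_1},f_B)+o(1).$$
By fact 3, $P(S\cap B\neq\emptyset)\to0$ in the iterated limit. Summing over $B$, we see that the probability that a marked cluster leaves $Q_4$ tends to zero.

**Comparison with zero boundary values.** Let $S'$ be as in (III). We have just shown that
$$P(S'\text{ contains a mark})=E\Big[1-\exp\Big(-L^{-2}\sum_{x\in S'\cap Q_1}|\varphi_x|\Big)\Big]\to0.$$
Thus $\varphi_{S'}(\Delta g)\to0$ in probability.

The measure $P_{S'}$ is a positive definite reweighting of $P^0_{Q_4}$. Lemmas 5(a) and 10(b) therefore give, for each $M>0$,
$$E_P\min\big(\varphi(\Delta g)^2,M\big)\le\operatorname{Var}^0_{Q_4}\varphi(\Delta g)+o(1).$$
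Use fact 1 and let $M\to\infty$. ∎

**Proof of Theorem 1.** Let $G(f)$ be a subsequential limit of $\operatorname{Var}^0_D\varphi(f)$. By (5), the form $\sigma^2G_D-G$ is positive semidefinite and continuous on $H^{-1}(D)$.

Apply Proposition 12 to translated and rescaled squares, and use monotonicity in the domain. It follows that this form vanishes on $\Delta g$ whenever $g$ is supported in a sufficiently small rational square inside $D$. By a partition of unity, it vanishes on all of $\Delta C_c^\infty(D)$, which is dense in $H^{-1}(D)$. So $G=\sigma^2G_D$. Now (5) and Lemma 5(b) give the first assertion.

As the lattice domain increases to $\mathbb Z^2$, the gradient laws are tight by (2). Their characteristic functions are monotone, so the laws converge.

Under the limit measure, $\operatorname{Var}\eta(F)$ is at least its value under $P^0_{Q_r}$. That value converges to $\sigma^2G_{Q_r}(\operatorname{div}F)$, which increases to $\sigma^2\|\mathcal PF\|_2^2$ as $r\to\infty$.

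For the upper bound, $\eta(\nabla^\perp g)$ is negligible for $g\in C_c^\infty$. Cut to a large free square, apply (A) to $F-\nabla^\perp g$, and minimise over $g$. ∎

## 7. The variance, the gap and the phase diagram

### The variance

Let $F$ be the gradient of the potential kernel of $\mathbb Z^2$, normalised to be a unit flow out of the origin. It satisfies $F(x)=x/(2\pi|x|^2)+O(|x|^{-2})$. Its restriction to the edges meeting the box is a flow for $-\varphi_0$, with $\sum F_e^2=\frac1{2\pi}\log L+O(1)$.

Cut into squares of fixed side $\ell$. On a square near $x$, the field $F$ is constant up to $O_\ell(|x|^{-2})$. The resulting errors in the variances are $O_\ell(|x|^{-3})$, which is summable. Hence
$$V(L)\le\big(s(\ell)+C/\ell\big)\frac{\log L}{2\pi}+O_\ell(1).\tag{16}$$

For the lower bound, take the covariance matrix in the box of radius $NL$ and subtract the one in the box of radius $2L$. The difference is positive semidefinite. So its average diagonal entry over the box of radius $L$ is at least its quadratic form at the uniform probability vector on that box.

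By stationarity and domain monotonicity, each of those diagonal entries has mean at most $V((N+1)L)-V(L)$. Theorem 1 and bounded convergence give, with $f=\frac14\mathbf 1_{Q_1}$,
$$\liminf_L\big[V((N+1)L)-V(L)\big]\ge\sigma^2\big(G_{Q_N}(f)-G_{Q_2}(f)\big)\ge\sigma^2\Big(\frac{\log N}{2\pi}-C\Big).$$
Sum over geometric scales and let $N\to\infty$. Together with (16), this proves the first assertion of Theorem 2.

### The gap

Suppose that $\sigma>0$. For a lattice square $B$, let $\tau_B$ be the mean of the averages of $\varphi$ along its four sides. Define
$$z(B)=E_B\cos(2\pi\tau_B).$$
By Lemma 5(b), $0<z(B)\le1$. This quantity plays the role of the vortex fugacity.

Fix a large multiple $N$ of 4, and divide a square $U$ of side $NL$ into squares of side $L$. Let $\mathcal B$ be the $N^2/4$ central ones. We claim that, with probability tending to one as $L\to\infty$,
$$z(U)\ge c\,N^{-\pi\sigma^2}\sum_{B\in\mathcal B}z(B),\tag{17}$$
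where $c>0$ does not depend on $N$.

**A flow from $B$ to $\partial U$.** Consider the $N\times N$ grid of squares, with $4N$ outgoing boundary edges. For each $B\in\mathcal B$, there is a unit flow on this grid with current $1/4$ on each edge at $B$, current $1/(4N)$ on each outgoing edge, and squared norm at most $\frac1{2\pi}\log N+C$.

To construct it, start with the gradient of the potential kernel centred at $B$. Its exit currents are $O(1/N)$. Spread each discrepancy from $1/(4N)$ along its row or column, and apply Lemma 6(a). This gives a correction of size $O(1/N)$ per edge. By adding circulations around the four faces at $B$, we make the correction vanish on the edges at $B$. The squared norm changes by $O(1)$.

Now refine this flow. Distribute each current evenly over the $L$ lattice edges crossing the corresponding side. Inside each square other than $B$, interpolate horizontal currents linearly along rows, and vertical currents linearly along columns. This preserves zero divergence exactly.

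We obtain a flow representation $Y_B$ of $\tau_U-\tau_B$ that uses no edge inside $B$. Up to a negligible form, $Y_B=\eta(F_B)$, where $F_B$ is piecewise affine. By convexity,
$$\int|F_B|^2\le\frac1{2\pi}\log N+C.\tag{18}$$

**Adding the contributions of the squares.** Let $P_0$ be the measure obtained by cutting $U$ into its $N^2$ squares. Choose a vertex $x_B\in B$, and define a linear form on the cut lattice by
$$\theta_B=2\pi\big(Y_B+\tau_B-\varphi_{x_B}\big).$$
On true gradients, every $\theta_B$ equals $2\pi\tau_U$ modulo $2\pi$. Fix $B_0\in\mathcal B$, and set
$$W=\prod_{B\in\mathcal B\setminus\{B_0\}}\frac{e^{\cos(\theta_B-\theta_{B_0})}}{I_0(1)}=\prod_{B\in\mathcal B\setminus\{B_0\}}\ \sum_{k\in\mathbb Z}r_ke^{ik(\theta_B-\theta_{B_0})},\qquad r_k=\frac{I_k(1)}{I_0(1)}.$$
The measure proportional to $WP_0$ is admissible. Since $W$ is constant on true gradients, conditioning this measure on true gradients gives $P_U$. Lemma 5(a) gives the first inequality in
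$$z(U)\ge\frac{E_0[W\cos\theta_{B_0}]}{E_0W}\ge\frac{r_1\sum_{B\in\mathcal B}\chi_0(\theta_B)}{E_0W}.$$
For the second inequality, expand $W$. All terms are nonnegative by Lemma 5(b). Keep the term in which all indices are zero, and the terms in which one index is 1 and the others are zero.

In the expansion of $E_0W$, each term factorises over the squares and the remaining edges. If an index $k_B$ is nonzero, then the factor belonging to $B$ has the form in (C), up to a negligible form. Here we use that $\tau_B-\bar\varphi_B$ is asymptotically $\eta(F)$ for an affine field $F$ on $B$. By dominated convergence, $E_0W\to1$ in probability.

Finally, independence, Lemma 5(b), (A) and (18) give, with probability tending to one,
$$\chi_0(\theta_B)=z(B)\,\chi_0(2\pi Y_B)\ge z(B)\,e^{-2\pi^2\operatorname{Var}_0Y_B}\ge c\,N^{-\pi\sigma^2}z(B).$$
This proves (17).

**Conclusion.** Let $q_L\in(0,1]$ be the largest median of $z(B)$ for a square of side $L$. The variables $z(B)$ are independent. So, for large $N$, with probability at least $3/4$ at least $N^2/16$ of them are at least $q_L$. By (17),
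$$q_{NL}\ge\frac c{16}N^{2-\pi\sigma^2}q_L\qquad\text{for all large }L.$$
If $\sigma^2<2/\pi$, we can choose $N$ so that the prefactor exceeds 2. Iteration then contradicts $q_L\le1$. This completes the proof of Theorem 2. ∎

### Proof of Corollary 3

We first check the hypotheses. Condition (W3) is clear for bounded $\beta$.

The function $e^{-c|k|^\alpha}$ satisfies (W1) for $0<\alpha\le2$, by Bernstein's theorem. For $1\le\alpha\le2$, the function $t\mapsto(j+t)^\alpha-t^\alpha$ is concave and nondecreasing. So $v_j$ is convex and nonincreasing in $|k|$, and Pólya's criterion gives (W2).

For the Bessel weights, (W1) is [AHPS, Lemma 9.6]. The function $y(x)=I_k(e^x)$ solves $y''=(k^2+e^{2x})y$ and is bounded near $-\infty$. For $\beta'<\beta$, the Feynman–Kac formula gives the classical Hartman–Watson type identity
$$\frac{I_k(\beta')}{I_k(\beta)}=E\exp\Big(-\frac{k^2T}2-\frac12\int_0^Te^{2B_s}\,ds\Big),$$
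where $B_s$ is Brownian motion started at $\log\beta'$ and $T$ is its hitting time of $\log\beta$. This ratio is therefore positive definite in $k$.

Next, $e^{-\beta}I_k(\beta)$ is the law at time $\beta$ of a rate-one simple random walk. Decomposing at the hitting time of $j$ writes $I_{j+|k|}(\beta)$ as a positive mixture of the functions $I_k(\beta')$ with $\beta'\le\beta$. This proves (W2).

In all cases, $w_{\beta'}/w_\beta$ is positive definite for $\beta'<\beta$. By Lemma 5(a), $\sigma^2$ is nondecreasing in $\beta$. By (4), it is locally an infimum of continuous functions, and hence it is right-continuous. It tends to zero as $\beta\to0$, since it is at most the variance of $w_\beta$.

For $p>1/2$ and large $\beta$, we have $V(L)\ge c\log L$, and hence $\sigma>0$. This is [DvEG, Theorem 1.6] for the discrete Gaussian and XY weights. Their proof for XY weights [DvEG, §4.6] applies unchanged to the others. It uses only (W1) and the fact that the mixing variance tends to infinity in probability as $\beta\to\infty$.

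The gap now gives the stated dichotomy, including the endpoint. For $p=1$, Lammers' dichotomy and Theorem 2 show that $\sigma>0$ exactly when $V(L)$ is unbounded. ∎

## 8. Non-convex potentials: proof of Theorem 4

We run the preceding argument conditionally on the mixing variables. Related domination arguments appear in [Se, DvEG].

Write $w=\int\mathsf g_J\,\pi(dJ)$, where $\mathsf g_J(k)\propto e^{-k^2/2J}$ is a probability mass function. Finite variance gives $\int J\,d\pi<\infty$. Each of our measures is then the $\eta$-marginal of independent pairs $(J_e,\eta_e)$ conditioned on $\eta\in\Lambda$, for a subgroup $\Lambda$. The conditional weights $\mathsf g_{J_e}$ satisfy (W1) and (W2). In place of (2), we have, for every flow,
$$\Psi_J\Big(\sum_eF_e\eta_e\Big)\le\frac12\sum_eJ_eF_e^2.\tag{19}$$

**Cutting increases $J$ stochastically.** With respect to the product measure, the law of $J$ has density proportional to $P_J(\Lambda)$, where $P_J=\bigotimes_e\mathsf g_{J_e}$. By Lemma 5(a), the expectation of a positive definite function under $P_J(\,\cdot\mid\Lambda)$ decreases in $J$.

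Applied to $e^{-a\eta_e^2}$, this shows that the density is log-supermodular. Applied to the indicator of a subgroup $\Lambda'\subset\Lambda$, it shows that $P_J(\Lambda')/P_J(\Lambda)$ is decreasing. The FKG inequality proves the assertion. In particular, $J$ is dominated by an i.i.d. integrable field.

**Statements (A), (B) and (C) hold conditionally on $J$, in probability.** Define $\sigma$ by (4), which requires only second moments.

For (A), couple $J\le J'$, where $J'$ belongs to the model cut into squares of side $\ell$. Then $\Psi_J$ is bounded by a sum of independent contributions from the squares and the remaining edges. After multiplication by $L^2$, each contribution converges in $L^1$ to half the corresponding conditional variance, by (19) and dominated convergence. The law of large numbers gives (A) as before.

The proof of (B) is unchanged, because (19) makes the conditional variances uniformly integrable.

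Lemma 8 now holds conditionally on $J$. The proof of Lemma 9 then gives (C) for the unconditioned measure. The conditional cosine expectations are nonnegative, so they also tend to zero in probability.

**Conclusion.** For fixed $n$, each flow used to prove Proposition 11 is bounded by $L^{-1}$ times a step function whose $L^2$ norm obeys the stated bound on $\|F\|_2$, up to a constant. For the cluster-dependent flows in (8), this step function is constant on cells. The law of large numbers for the dominating field therefore turns (19) into the estimates previously obtained from (2). Negligible forms remain harmless by uniform integrability. No truncation at height $\sqrt L$ is needed, since (19) holds for all flows.

Proposition 11 thus holds conditionally on $J$, in probability, with a deterministic limit. Averaging over $J$ gives convergence in law.

The proof of the gap uses only Lemma 5, (C) and the variance form of (A). The proof of (16) uses only second moments. Both therefore apply to $w$, which proves the remaining assertions. ∎
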